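\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\def\pa{\partial}
\def\ra{\rightarrow}
\def\ve{\varepsilon}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{theo}{Theorem}[section]
\newenvironment{demo}{\noindent{\it Proof.--}}{\hfill$\square$\medskip}

\begin{document}

\title{Escape functions on hypersurfaces of contact manifolds\\
and application to robust non-convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper carries over to contact topology the escape functions which Colin de Verdi\`ere \cite{CdV-20} constructed for Hamiltonians of degree $0$, and uses them to disprove a conjecture of Chaidez. Throughout, $Y$ is a manifold of dimension $2n+3$ with a cooriented contact structure, and $Z\subset Y$ is a smooth, closed, connected and cooriented hypersurface. One says that $Z$ is {\it convex} if some contact vector field is transverse to it.

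In dimension $3$, convex surfaces are $C^\infty$-dense \cite{Gi-91}. In higher dimensions, convex hypersurfaces are $C^0$-dense by a theorem of Honda and Huang \cite{HH-19,EP-22}. However, Chaidez \cite{Ch-24} found hypersurfaces which are {\it robustly non-convex}: they have a $C^2$-neighbourhood containing no convex hypersurface. The problem is to find which feature of the characteristic foliation causes this. He proposed the following answer.

\medskip
\noindent{\bf Cycles conjecture} \cite{Ch-24}. {\it $Z$ is robustly non-convex if and only if its characteristic foliation has a robust heterodimensional cycle between a positive and a negative hyperbolic orbit.}
\medskip

Such a cycle does prevent convexity, so the question is whether it has to be there. Our method comes from \cite{CdV-20}. The cone over $Z$ in the symplectization is an energy shell of a Hamiltonian of degree $0$, and $Z$ is convex exactly when this shell has an escape function. The existence of such a function is governed by the growth of the frequency along the leaves or, equivalently, by the contraction of volumes. The link with characteristic foliations is noted in \cite{CdV-20} and exploited in \cite{LMR-24}, in both cases for surfaces.

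Compared with \cite{Ch-24,HH-19,EP-22}, we obtain three results. The main one is Theorem \ref{theo:main}: {\bf the cycles conjecture is false in every contact manifold of dimension at least $5$.} We construct a $C^2$-open set of non-convex hypersurfaces, none of which has a heteroclinic cycle containing orbits of both signs. In dimension $5$, they have no heterodimensional cycle of closed leaves at all.

The second result is that a hypersurface whose foliation satisfies Axiom A and strong transversality is convex (Theorem \ref{theo:smale}). This was also conjectured in \cite{Ch-24}, where work on it with Eliashberg and Pancholi is announced; the Morse--Smale case is due to Giroux \cite{Gi-91} and Breen \cite{Br-21}. Both results rest on a necessary and sufficient condition for convexity (Theorem \ref{theo:escape}). The third result improves the Honda--Huang theorem from $C^0$ to the H\"older topologies $C^\nu$, for all $\nu<1$, and shows that our counterexamples are dense in these topologies (Theorem \ref{theo:holder}). The $C^1$ topology is not treated here.

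Several ingredients are borrowed. Blenders are due to Bonatti and D\'{\i}az \cite{BD-96}, and the first contact blender is in \cite{Ch-24}. Retrograde connections are a known obstruction to convexity \cite{Gi-91,HH-19,Br-21}. A robust non-transverse connection without return already underlies Smale's example \cite{Sm-66}. Plugs and their mirror images go back to Wilson \cite{Wi-66}, and plugs made by adding an exact form to a Liouville form appear in \cite{BC-25}. Local constructions of robustly non-convex hypersurfaces by means of cycles are the subject of work of Chaidez and M. Huang announced in \cite{Ch-24}; what matters here is the absence of cycles.

Section \ref{sec:shell} sets up the dynamics on the energy shell. The criterion for convexity is proved in Section \ref{sec:escape} and applied to Smale foliations in Section \ref{sec:smale}. In Section \ref{sec:plug} we place a blender in a plug whose flow contracts volume everywhere, and in Section \ref{sec:main} we join this plug to its mirror image. Section \ref{sec:holder}, on H\"older approximation, is the only one that depends on the plugs of \cite{EP-22}. Some questions are listed in Section \ref{sec:pb}, and two Appendices contain elementary facts.

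\section{Hypersurfaces as energy shells}\label{sec:shell}

Let $\alpha$ be a contact form and $R$ its Reeb field. The contact vector fields are the fields $X_f$, $f\in C^\infty(Y)$, defined by $\alpha(X_f)=f$ and $\iota(X_f)d\alpha=(Rf)\alpha-df$. They satisfy
\begin{equation}\label{equ:bracket}
X_fg-f\,Rg=d\alpha(X_f,X_g),
\end{equation}
which is antisymmetric in $f$ and $g$. Let $h$ be a defining function of $Z$ compatible with the coorientation. We call $(\alpha,h)$ a {\it normalization}. By (\ref{equ:bracket}), $X_hh=h\,Rh$, so $X_h$ is tangent to $Z$. We put
\[ \beta:=\alpha|_{TZ},\qquad W:=-X_h|_Z,\qquad a:=Rh|_Z . \]
Then $\beta(W)=0$ and $\iota(W)d\beta=-a\beta$. The oriented orbits of $W$ are the leaves of the {\it characteristic foliation}. The field $W$ vanishes exactly where $\beta$ does. At such a singular point $dh=a\alpha$, hence $a\neq0$. If $\phi_\tau$ is the flow of $W$, we have
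\begin{equation}\label{equ:A}
\phi_\tau^\star\beta=e^{-A(\cdot,\tau)}\beta,\qquad A(m,\tau):=\int_0^\tau a(\phi_{\tau'}(m))\,d\tau' .
\end{equation}
On a transversal to $W$, $\beta$ is a contact form, and following the leaves gives contactomorphisms between transversals. For the volume form $\mu=\alpha\wedge(d\alpha)^{n+1}/dh$ on $Z$, the identities ${\cal L}_{X_h}\alpha=(Rh)\alpha$ and $X_hh=h\,Rh$ give
\begin{equation}\label{equ:div}
{\rm div}_\mu W=-(n+1)a .
\end{equation}

On the symplectization $\{\rho\alpha~|~\rho>0\}$, the function $h$ is homogeneous of degree $0$. Its Hamiltonian field on the shell $\Sigma=\R^+\times Z$ is ${\cal X}_h=a\pa_\rho+\rho^{-1}W$. When $Y$ is a cosphere bundle, this is the setting of \cite{CdV-20} and $\rho$ is the frequency. Along a leaf, the frequency is multiplied by $e^{A}$.

The Reeb field of $e^g\alpha$ is $X_{e^{-g}}$. Using (\ref{equ:bracket}), we see that the normalization $(e^g\alpha,e^{g'}h)$ replaces $W$ and $a$ by
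\begin{equation}\label{equ:change}
e^{g'-g}W\qquad{\rm and}\qquad e^{g'-g}(a-Wg).
\end{equation}
Hence the following notions do not depend on the normalization.

\begin{defi}
The leaf through $m$ is {\rm bounded} if $\sup_{\tau\in\R}A(m,\tau)<\infty$. A closed leaf is {\rm contracting} if the integral of $a$ over a period is $>0$, and {\rm expanding} if it is $<0$. A singular point is contracting if $a>0$ there, and expanding if $a<0$.
\end{defi}

By (\ref{equ:div}), contracting and expanding orbits are the negative and positive orbits of \cite{Br-21,Ch-24}. A singular point is never a bounded leaf.

\section{Escape functions}\label{sec:escape}

A function of degree $1$ on $\Sigma$ has the form $k=\rho\kappa$ with $\kappa\in C^\infty(Z)$, and ${\cal X}_hk=W\kappa+a\kappa$.

\begin{defi}
As in \cite{CdV-20}, $k=\rho\kappa$ is an {\rm escape function} if $W\kappa+a\kappa>0$ on $Z$.
\end{defi}

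Theorem 3.1 of \cite{CdV-20} says that an escape function exists if and only if the foliation flows from a repellor on which volume is expanded to an attractor on which it is contracted. We need a version of this statement which can be tested on one leaf at a time.

\begin{theo}\label{theo:escape}
The following are equivalent:
\begin{enumerate}
\item $Z$ is convex;
\item there is an escape function on $\Sigma$;
\item no leaf is bounded.
\end{enumerate}
\end{theo}

The equivalence of 1 and 2 is Giroux's criterion \cite{Gi-91} in other words. To go from 3 to 2, we use the classical argument for linear flows without bounded orbits \cite{SS-74,Ma-77} and the form of Lyapunov function introduced by Lewowicz \cite{Le-80}.

\medskip
\begin{demo}
By (\ref{equ:bracket}), $X_\kappa h=W\kappa+a\kappa$ on $Z$ for every $\kappa\in C^\infty(Y)$. Since $Z$ is connected and $\kappa$ can be replaced by $-\kappa$, 1 and 2 are equivalent.

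Assume 2, with $W\kappa+a\kappa\geq\delta>0$. Along a leaf, $k(\tau):=e^{A(m,\tau)}\kappa(\phi_\tau(m))$ satisfies $k'\geq\delta e^{A}$. If the leaf is bounded, then $k$ is bounded, so $e^A$ is integrable on $\R$. As $\pa_\tau A$ is bounded, $e^A$ tends to $0$ at both ends. Then so does $k$, which is impossible for a strictly increasing function.

Assume 3. By compactness there is $T_0$ such that, for every $m$, $A(m,\tau)>1$ for some $|\tau|\leq T_0$. Let $T=NT_0$. Using the cocycle property of $A$ $N$ times, we get $\max_{|\tau|\leq T}A(m,\tau)\geq N$. The maximum is reached within distance $T_0$ of $T$ or of $-T$, since otherwise one more step would increase it. Hence
\[ \max\big(A(m,T),A(m,-T)\big)\geq N-T_0\|a\|_\infty , \]
and we choose $N$ so that the right-hand side exceeds $\log2$. The smooth function
\[ \kappa(m):=\int_0^T\big(e^{A(m,\tau)}-e^{A(m,-\tau)}\big)\,d\tau \]
satisfies $W\kappa+a\kappa=e^{A(\cdot,T)}+e^{A(\cdot,-T)}-2>0$.
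\end{demo}

\begin{rem}\label{rem:div}
Let $\rho\kappa$ be an escape function. On the {\rm dividing set} $\Gamma:=\{\kappa=0\}$ we have $W\kappa>0$, so $\Gamma$ is a closed transversal. On $Z\setminus\Gamma$, the normalization $(\alpha/|\kappa|,h/|\kappa|)$ replaces $a$ by $(W\kappa+a\kappa)/\kappa$, which has the sign of $\kappa$. In particular $\Gamma\neq\emptyset$, because a divergence has integral zero.
\end{rem}

\section{Smale foliations}\label{sec:smale}

The foliation is {\it Smale} if $W$ satisfies Axiom A and the strong transversality condition. We use only one consequence of this. At every non-singular point $m$,
\begin{equation}\label{equ:trans}
T_mZ=\R W+E^s_m+E^u_m ,
\end{equation}
where $E^s_m$ (resp. $E^u_m$) is the space of vectors $v$ with $|d\phi_\tau(v)|\ra0$ as $\tau\ra+\infty$ (resp. $\tau\ra-\infty$). Indeed, $m$ lies on the strong stable manifold of a non-wandering point and on the strong unstable manifold of another. Their tangent spaces are contained in $E^s_m$ and $E^u_m$.

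\begin{theo}\label{theo:smale}
If the characteristic foliation of $Z$ is Smale, then $Z$ is convex.
\end{theo}

\begin{demo}
Suppose that the leaf through $m$ is bounded. Then $m$ is not singular. By (\ref{equ:A}), $\beta_m(v)=e^{A(m,\tau)}\beta(d\phi_\tau(v))$ for all $v$ and $\tau$. Letting $\tau\ra\pm\infty$, we see that $\beta_m$ vanishes on $E^s_m$ and on $E^u_m$. It also vanishes on $W$. So $\beta_m=0$ by (\ref{equ:trans}), a contradiction. We conclude by Theorem \ref{theo:escape}.
\end{demo}

For cosphere bundles, this extends the existence of an escape function in Theorem 6.1 of \cite{CdV-20} from Morse--Smale foliations of surfaces to Smale foliations in any dimension.

\section{A contracting plug containing a blender}\label{sec:plug}

From now on $n\geq1$. We use on $\R^{2n+3}$ the coordinates $(x,y,z,s,t)$, with $x,y\in\R^n$, and the forms
\[ \alpha_0=dz-y\cdot dx,\qquad\alpha=\alpha_0-t\,ds . \]
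For $h=t+H(s,x,y,z)$, the definitions of Section \ref{sec:shell} give
\begin{equation}\label{equ:graph}
\dot s=1,\quad\dot x=H_y,\quad\dot y=-H_x-yH_z,\quad\dot z=y\cdot H_y-H,\qquad a=H_z .
\end{equation}
So the leaves of $\Pi:=\{t=0\}$ are the lines directed by $\pa_s$. The leaves of the graph $t=-H$ describe the contact isotopy of $(\R^{2n+1},\alpha_0)$ with Hamiltonian $-H$. A {\it plug} is the image of $\Pi$ by a compactly supported isotopy of $\R^{2n+3}$.

\subsection{An affine blender}

Let $e=(1,0,\dots,0)\in\R^n$. For $j\in\{-1,0,1\}$, we define
\[ \ell_j(x,y,z):=\Big(20(x-je),\ \frac{y}{30}+je,\ \frac23z+20j(x_1-j)+50j\Big). \]
Then $\ell_j^\star\alpha_0=\frac23\alpha_0$ and
\[ \ell_j^{-1}(x,y,z)=\Big(je+\frac{x}{20},\ 30(y-je),\ \frac32(z-jx_1-50j)\Big). \]
We introduce the convex sets
\begin{gather*}
V_j:=\{|x-je|\leq1/4,\ |y|\leq4\}\subset\R^{2n},\\
B_j:=\{|x|\leq2,\ |y-je|\leq1/10,\ |z|\leq100\}\subset\R^{2n+1}.
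\end{gather*}
The set $\ell_j^{-1}(B_j)$ lies in the interior of $V_j\times[-300,300]$. An {\it upright disc} is a graph $\{(F(y),y,G(y))~|~|y|\leq2\}$, where $F$ and $G$ are $1$-Lipschitz, $|F|\leq2$ and $|G|\leq100$.

\begin{lemm}\label{lemm:blender}
Let $g_j:B_j\ra\R^{2n+1}$ be $C^1$-close enough to $\ell_j^{-1}$. Then every upright disc contains a point $m_0$ for which there is an infinite sequence $m_{i+1}=g_{j_i}(m_i)$ with $m_i\in B_{j_i}$.
\end{lemm}

\begin{demo}
Given an upright disc $D_0$, take $j=1$ if $G(0)\geq0$ and $j=-1$ otherwise, so that $|G(0)-50j|\leq50$. The part of $D_0$ over the points $y=je+v/30$, $|v|\leq3$, lies in $B_j$. Its image by $\ell_j^{-1}$ is parametrized by
\[ v\mapsto\Big(je+\frac{F}{20},\ v,\ \frac32(G-jF_1-50j)\Big). \]
The first component is bounded by $1.1$, the last one by $80$, and both are $\frac1{10}$-Lipschitz in $v$.

Replacing $\ell_j^{-1}$ by $g_j$ adds to this parametrization a map whose supremum and Lipschitz constant are small, uniformly in $D_0$. The middle component is then still bi-Lipschitz, and its image contains $\{|y|\leq2\}$. So $g_j(D_0\cap B_j)$ contains an upright disc $D_1$.

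Repeating this gives indices $j_i$ and upright discs $D_{i+1}\subset g_{j_i}(D_i\cap B_{j_i})$. The points of $D_0$ whose first $i$ images stay in the successive sets $D_k\cap B_{j_k}$ form a decreasing sequence of non-empty compact sets. Take $m_0$ in their intersection.
\end{demo}

\subsection{A suspension on which $a$ is constant}

Let $\gamma:=\log(3/2)$.

\begin{lemm}\label{lemm:susp}
There is a smooth function $H(\theta,x,y)$, $1$-periodic in $\theta$ and compactly supported in $(x,y)$, with the following property. The flow (\ref{equ:graph}) of $H+\gamma z$, with $\theta$ in place of $s$, has a time-one map equal to $\ell_j$ on $V_j\times\R$ for each $j$.
\end{lemm}

\begin{demo}
The flow of $\gamma z$ is $E_\theta(x,y,z)=(x,e^{-\gamma\theta}y,e^{-\gamma\theta}z)$. The map $E_1^{-1}\ell_j$ preserves $\alpha_0$ and covers the symplectic map
\[ (x,y)\mapsto\Big(20(x-je),\ \frac y{20}+\frac32je\Big). \]
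We reach this map from the identity of $V_j$ in four steps:
\begin{enumerate}
\item translate $x$ by $20je$;
\item apply ${\rm diag}(c,1/c)$ about the centre, with $c$ going from $1$ to $20$;
\item translate $y$ by $\frac32je$;
\item translate $x$ by $-21je$.
\end{enumerate}
The three moving sets stay disjoint. They are separated by $x_1$ during the first three steps and by $y_1$ during the last one. Cutting off their Hamiltonians, we get a compactly supported function $K(\theta,x,y)$, vanishing for $\theta$ near $0$ and $1$, which generates the three motions.

Let $\Psi_\theta$ be the flow (\ref{equ:graph}) of $K$; it preserves $\alpha_0$. On $V_j\times\R$, the maps $\Psi_1$ and $E_1^{-1}\ell_j$ cover the same map, so they differ by a translation in $z$. We remove it by adding to $K$ a function of $\theta$ near the $j$-th moving set. Finally, $E_\theta\Psi_\theta$ is the flow of $\gamma z+H$ with $H=e^{-\gamma\theta}K(\theta,x,e^{\gamma\theta}y)$.
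\end{demo}

\subsection{Placing the suspension in a plug}

Let $p:=(e/2,0,0)$. This point belongs to $B_0$ and to none of the sets $V_j\times\R$.

\begin{prop}\label{prop:plug}
There are $L>1$ and a plug $P_1$, equal to $\Pi$ outside a compact subset of $\{-L<s<-1\}$, with the following properties.
\begin{enumerate}
\item For some normalization, $a\equiv1$ on $P_1$.
\item There is a transversal $S\subset P_1$, identified contactomorphically with an open subset of $(\R^{2n+1},\alpha_0)$, such that following the leaves from $V_j\times[-300,300]\subset S$ back to $S$ gives the map $\ell_j$. These arcs of leaves fill a compact set $C\subset\{-L<s<-1\}$.
\item The leaf through $p\in S$ reaches $\{s=-1\}$ in positive time.
\end{enumerate}
\end{prop}

\begin{demo}
{\it Liouville graphs.} Put $u=e^{-s}t$ and $\zeta=z-t$. Then
\[ e^{-s}\alpha=du+\lambda,\qquad\lambda:=e^{-s}(d\zeta-y\cdot dx). \]
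The form $\lambda$ lives on the space $\Omega$ with coordinates $(x,y,\zeta,s)$. For $f\in C_c^\infty(\Omega)$, the graph $\{u=f\}$ is a plug. With the normalization $(e^{-s}\alpha,u-f)$, we have $a\equiv1$, $\beta=\lambda+df$ and $W=W_f$, where
\[ \iota(W_f)d\lambda=-(\lambda+df). \]
For $f=0$, this field is $\pa_s$. The coordinates $Q=(x,\zeta)$ and $\xi=e^{-s}(-y,1)$ identify $(\Omega,\lambda)$ with the half-space $\{\xi_{n+1}>0\}$ of $(T^\star\R^{n+1},\xi\cdot dQ)$.

\smallskip
{\it The model.} Let $N$ be the hypersurface $\{t+H+\gamma z=0\}$ of Lemma \ref{lemm:susp}, with $\theta\in\R/\Z$. Denote its form by $\beta_N$ and its field by $W_N$, so that $\iota(W_N)d\beta_N=-\gamma\beta_N$. Let $C\subset N$ be the union of the arcs of duration $1$ starting from the sets $\{\theta=0\}\times V_j\times[-300,300]$. Let $c_0$ be the arc of duration $1/2$ starting from $p\in\{\theta=0\}$. Note that $p=\ell_0(e/40,0,0)\in C$. Choose a closed ball $B\subset\R^{2n+1}$ such that ${\cal T}:=\R/\Z\times B$ contains $C\cup c_0$ in its interior.

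Forgetting $z$ identifies $N$ with $T^\star(\R^n\times\R/\Z)$, the momenta being $(-y,-t)$, and $\beta_N$ is the canonical form plus $dz$. Since $n\geq1$, $\R^n\times\R/\Z$ is diffeomorphic to an open subset of $\R^{n+1}$. The cotangent lift, followed by a translation in $\xi_{n+1}$, embeds a neighbourhood of ${\cal T}$ in $\Omega$. There we have $\beta_N=\lambda+df_*$ for some function $f_*$, and hence $W_{f_*}=W_N/\gamma$.

\smallskip
{\it The exit.} The arc $c_0$ meets $C$ only at $p$. The equations for $(x,y)$ do not involve $z$, so the flow of $W_N$ permutes the lines parallel to the $z$-axis. The line of this kind through $p$ misses the sets $V_j\times\R$. Hence the one through the end of $c_0$ misses $C$, and we can follow it out of ${\cal T}$. The set $\Omega\setminus{\cal T}$ is connected, because ${\cal T}$ is a tubular neighbourhood of a circle.

We thus find a proper smooth embedding $c:[0,\infty)\ra\Omega$ which meets $C$ only at $c(0)=p$. It can be chosen to be an integral curve of $W_{f_*}$ for small times and of $\pa_s$ for large times. Lemma \ref{lemm:leaf} gives $f\in C_c^\infty(\Omega)$ such that $df=df_*$ near $C$ and $c$ is an integral curve of $W_f$.

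We take for $P_1$ the graph of $f$, translated in $s$ so that $C$ and the support of $f$ lie in $\{s<-1\}$. We take for $S$ the part of $\{\theta=0\}$ in a small neighbourhood of $C$.
\end{demo}

\section{Robust non-convexity without cycles}\label{sec:main}

Chain recurrence and heteroclinic cycles are defined in Appendix \ref{app:chain}.

\begin{theo}\label{theo:main}
Let $\dim Y\geq5$, let $Z\subset Y$ be convex, and let $U$ be a neighbourhood of a point of its dividing set. There is a hypersurface $Z'$, obtained from $Z$ by an isotopy supported in $U$, such that every hypersurface $Z''$ which is $C^2$-close enough to $Z'$ has the following properties.
\begin{enumerate}
\item $Z''$ is not convex.
\item For some normalization, $a$ does not vanish on the chain recurrent set of $Z''$. No heteroclinic cycle of $Z''$ contains both a contracting and an expanding orbit, closed or singular.
\item If $\dim Y=5$, all hyperbolic closed leaves in a heteroclinic cycle of $Z''$ have the same index.
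\end{enumerate}
\end{theo}

Every contact manifold contains convex hypersurfaces, for instance small spheres in a Darboux chart. The theorem therefore disproves the cycles conjecture in all contact manifolds of dimension at least $5$.

\subsection{Construction of $Z'$}

The origin of $S$ is a hyperbolic fixed point of $\ell_0(x,y,z)=(20x,y/30,2z/3)$. It lies on a hyperbolic closed leaf $\gamma_1$ of $P_1$. The unstable manifold of $\gamma_1$ has dimension $n+1$ and contains a neighbourhood of $p$ in
\[ \Lambda:=\{y=0,\ z=0\}. \]
By item 3 of Proposition \ref{prop:plug}, following the leaves defines a contactomorphism $\Phi$ from a neighbourhood of $p$ in $S$ to an open subset of $\Pi\cap\{s=-1\}=\R^{2n+1}$.

The involution $J(x,y,z,s,t):=(x,y,z,-s,-t)$ preserves $\alpha$ and $\Pi$, and reverses the coorientation of $\Pi$. Let $P_2:=J(P_1)$, cooriented like $\Pi$ at infinity. Its leaves are the images of those of $P_1$ with the opposite orientation, and $a\equiv-1$ on $P_2$ for some normalization. The closed leaf $\gamma_2:=J(\gamma_1)$ is hyperbolic, and its stable manifold is the image of the unstable manifold of $\gamma_1$. So the leaves entering $P_2$ at $s=1$ through $\Phi(\Lambda)$, close to $\Phi(p)$, converge to $\gamma_2$.

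Consider the flow (\ref{equ:graph}) of $\frac12(|x-e/2|^2+|y|^2)$. It fixes $p$, rotates $(x-e/2,y)$ and preserves $z-\frac12(x-e/2)\cdot y$. After a quarter of a turn, it maps
\[ \Delta:=\{x=e/2,\ z=0\} \]
onto $\Lambda$. We conjugate this isotopy by $\Phi$ and cut off its Hamiltonian outside a neighbourhood of $\Phi(p)$. By (\ref{equ:graph}), the resulting isotopy is realized by a graph $t=-H_1$, with $H_1$ compactly supported in $\{|s|<1\}$. Let $P$ be the plug equal to $P_1$ for $s\leq-1$, to this graph for $|s|\leq1$, and to $P_2$ for $s\geq1$. By construction:
\begin{itemize}
\item[$(\star)$] for small $r>0$, the disc $\Delta_r:=\Delta\cap\{|y|\leq r\}\subset S$ lies in the stable manifold of $\gamma_2$ in $P$.
\end{itemize}
We fix an integer $k\geq1$ such that $(\star)$ holds on a neighbourhood of $\Delta_r$ in $\Delta$, with $r=3\cdot30^{-k}$.

Now let $\rho\kappa$ be an escape function for $Z$, with dividing set $\Gamma$, and let $m\in\Gamma$ be the given point. For small $|s|$, the hypersurfaces $\Gamma_s:=\phi_s(\Gamma)$ are disjoint closed transversals. Choose Darboux coordinates $(x,y,z)$ on $\Gamma$ centred at $m$. By (\ref{equ:A}), $\beta$ is a positive multiple of $\alpha_0$ in the coordinates $(x,y,z,s)$.

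A contact structure is determined near a hypersurface by the form which it induces on it, up to a positive factor (Givental, see Proposition 3.2 of \cite{EP-22}). So these coordinates extend to a contact chart $(x,y,z,s,t)$, contained in $U$, in which $Z=\Pi$. The dilations
\[ \delta_\ve(x,y,z,s,t):=(\ve x,\ve y,\ve^2z,\ve s,\ve t) \]
are contactomorphisms preserving $\Pi$. For small $\ve$, we define $Z'$ by replacing $\Pi$ with $\delta_\ve P$ in the chart. We keep the names $S,C,\gamma_2,\Delta_r$ for the images of these objects.

If $Z''$ is $C^2$-close to $Z'$, it is a graph over $Z'$, and we use this to identify the two. Any normalization of $Z'$ then gives one of $Z''$ such that $W''$ is $C^1$-close to $W'$ and $a''$ is $C^0$-close to $a'$.

\subsection{A bounded leaf}

We prove item 1. Choose the normalization so that $a'=1$ near $C$ and $a'=-1$ near $\gamma_2$.

The hyperbolic leaf $\gamma_2$ persists as a closed leaf $\gamma_2''$ of $Z''$, and compact parts of its stable manifold depend continuously on the vector field in the $C^1$ topology \cite{PdM-82}. This manifold has dimension $n+1$ and is transverse to $S$. By $(\star)$, there is a disc $\Delta''\subset S$, $C^1$-close to $\Delta_r$, all of whose leaves converge to $\gamma_2''$.

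Following the leaves of $Z''$ backwards from $S$ to $S$ gives maps $g_j$, defined near $B_j$ and $C^1$-close to $\ell_j^{-1}$. The corresponding arcs stay close to $C$. We have $\ell_0^{-i}(\Delta_r)\subset B_0$ for $i<k$, and
\[ \ell_0^{-k}(\Delta_r)=\{x=20^{-k}e/2,\ z=0,\ |y|\leq3\}. \]
Hence $g_0^k(\Delta'')$ contains an upright disc. By Lemma \ref{lemm:blender}, some point $m''\in\Delta''$ has its whole backward leaf in a small neighbourhood of $C$, where $a''>1/2$. Its forward leaf ends in a small neighbourhood of $\gamma_2$, where $a''<-1/2$. Therefore $A(m'',\tau)\ra-\infty$ as $\tau\ra\pm\infty$. This leaf is bounded, and $Z''$ is not convex by Theorem \ref{theo:escape}.

\subsection{Absence of cycles}

We prove item 2. The four hypersurfaces $\Gamma_s$ with $s=-\ve L,-\ve,\ve,\ve L$ are contained in $Z'$. Each of them separates $Z'$ and is crossed by the leaves in one direction only. So they do not meet the chain recurrent set ${\cal R}$ of $Z'$. Thus ${\cal R}$ is the disjoint union of compact invariant sets ${\cal R}_1,\dots,{\cal R}_5$, one in each of the five successive regions which they bound.

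\begin{itemize}
\item The first region lies in $Z\cap\{\kappa<0\}$ and the fifth in $Z\cap\{\kappa>0\}$. By Remark \ref{rem:div}, there are normalizations with $a<0$ near ${\cal R}_1$ and $a>0$ near ${\cal R}_5$.
\item In the third region, $s$ increases along the leaves at a rate bounded from below. So ${\cal R}_3=\emptyset$.
\item Outside the modified part of $Z'$, the leaves in the second region are segments directed by $\pa_s$. A leaf which stays in this region must therefore meet the modified part and stay in the chart. So ${\cal R}_2\subset\delta_\ve P_1$, and there is a normalization with $a>0$ near ${\cal R}_2$. In the same way, there is one with $a<0$ near ${\cal R}_4$.
\end{itemize}

These compact sets are disjoint, so one normalization of $Z'$ agrees with each of these near the corresponding set. Then $a'\neq0$ on ${\cal R}$. The chain recurrent set of $Z''$ lies in a small neighbourhood of ${\cal R}$, so $a''$ does not vanish on it. A heteroclinic cycle is a connected subset of the chain recurrent set. Hence $a''$ has a constant sign on it, which proves item 2.

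For item 3, let $n=1$ and consider a cycle on which $a''>0$. The return map of a closed leaf in this cycle is a contactomorphism of a $3$-dimensional transversal. Its multipliers are $\mu_0=e^{-A}<1$, where $A$ is taken over a period, and two multipliers $\mu_1,\mu_2$ on the contact plane, with $\mu_1\mu_2=\mu_0$. At most one of them has modulus $>1$. A sink cannot belong to a cycle, so every hyperbolic closed leaf of the cycle has exactly one unstable multiplier. The case $a''<0$ follows by reversing time. This ends the proof of Theorem \ref{theo:main}. \hfill$\square$

\section{H\"older approximation}\label{sec:holder}

\begin{theo}\label{theo:holder}
Let $\dim Y\geq5$ and $\nu<1$. The inclusion of any hypersurface $Z$ is a $C^\nu$-limit of embeddings, isotopic to it, whose images are convex. It is also a $C^\nu$-limit of such embeddings whose images have the properties of $Z'$ in Theorem \ref{theo:main}.
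\end{theo}

\subsection{Rescaling one plug}

\begin{lemm}\label{lemm:scale}
Let $P$ be a plug. For $\ve<1$, $\delta_\ve P$ has a parametrization $F_\ve:\Pi\ra\R^{2n+3}$, isotopic to the inclusion and equal to it outside a Euclidean ball of radius $O(\ve)$. It moves points by $O(\ve)$, and its Lipschitz constant is bounded independently of $\ve$.
\end{lemm}

\begin{demo}
Let $F$ parametrize $P$ and be the inclusion outside a cube $K$ centred at $0$. Choose compactly supported functions $\chi(x,y,s)\in[0,1]$ and $b(z)$, with $\chi=1$ and $b(z)=z$ on $K$, and $b'\leq1$ everywhere. Then
\[ \Theta_\ve(x,y,z,s):=\big(x,\ y,\ z-(1-\ve)\chi b,\ s\big) \]
is a diffeomorphism of $\Pi$. Its support and its derivative are bounded uniformly in $\ve$. Put
\[ F_\ve(v):=\delta_\ve F\delta_\ve^{-1}\big(\ve\Theta_\ve(v/\ve)\big). \]
On $\ve K$ we have $F_\ve(v)=\delta_\ve F(v/\ve)$, and outside $\ve K$ we have $F_\ve(v)=\ve\Theta_\ve(v/\ve)$. Both expressions have uniformly bounded derivatives.
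\end{demo}

By interpolation, a family with these two bounds is within $O(\ve^{1-\nu})$ of the inclusion in $C^\nu$. So the second assertion of Theorem \ref{theo:holder} follows from the first one and the construction of $Z'$.

\subsection{Spreading many plugs along the leaves}

Let $D\subset\R^{2n+1}$ be the standard contact disc of \cite{EP-22}, with $0$ in its interior. A {\it $\sigma$-plug} is a plug whose modified part lies over the interior of $D\times[0,1]$ and such that:
\begin{itemize}
\item its foliation is Morse--Smale and has a Morse Lyapunov function;
\item each leaf entering $D$ at distance $>\sigma$ from $\pa D$ is {\it trapped}, that is, converges to a singular point;
\item each other entering leaf is trapped or exits at distance $<\sigma$ from its entry point.
\end{itemize}
We use two results of Eliashberg and Pancholi \cite{EP-22}.
\begin{itemize}
\item[(E1)] For every $\sigma>0$ there is a $\sigma$-plug (Proposition 4.1).
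\item[(E2)] After a $C^\infty$-small perturbation of $Z$, there are $\sigma>0$ and finitely many disjoint flow boxes $D\times[0,1]$ in $Z$ with the following property. Inserting a $\sigma$-plug in each box gives a $C^\infty$-limit of convex hypersurfaces. (These are Lemmas 2.6, 3.3, 3.10 and Corollary 3.4, by which Theorem 3.11 is reduced there to Proposition 4.1.)
\end{itemize}
It is thus enough to build, for a given $\sigma$, a family of $\sigma$-plugs whose parametrizations move points by $O(\ve)$ and are uniformly Lipschitz as $\ve\ra0$. The contactomorphism $(s,t)\mapsto(ls,t/l)$ allows us to work over $D\times[0,l]$, for any fixed $l$.

\medskip
{\it Choice of a small plug.} The maps
\[ T_g(x,y,z):=(x+x_g,\ y+y_g,\ z+z_g+y_g\cdot x),\qquad g\in\R^{2n+1}, \]
preserve $\alpha_0$ and form the Heisenberg group. Let $B(g,r)$ denote the balls of an invariant Riemannian distance $d$, and choose $r$ with $B(0,3r)\subset D$. Let ${\cal G}$ be a maximal $r$-separated set. There is an integer $M$ such that each ball of radius $r$ meets at most $M$ of the discs $T_gD$, $g\in{\cal G}$. By (E1), we can fix a $\sigma_0$-plug $P_0$ which traps all leaves entering through $B(0,2r)$ and displaces the passing leaves by less than $r/(M+1)$ for $d$.

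\medskip
{\it Placing the copies.} We have $\delta_\ve T_g=T_{\delta_\ve g}\delta_\ve$, and the affine maps $T_{g'}$, $g'\in D$, are uniformly bi-Lipschitz. So, by Lemma \ref{lemm:scale}, if $\delta_\ve g\in D$, the copy $\delta_\ve T_gP_0$ has a uniformly Lipschitz parametrization. This parametrization is supported within Euclidean distance $C_1\ve$ of the centre $(\delta_\ve g,0)$. We keep the $g\in{\cal G}$ for which $\delta_\ve g$ is in $D$, at distance more than $C_1\ve$ from $\pa D$.

The sets $\delta_\ve B(g,r/2)$ are disjoint. Their volume is a constant times $\ve^{2n+2}$, and their Euclidean diameter is $O(\ve)$. A Euclidean ball of radius $O(\ve)$ in $\R^{2n+1}$ has volume $O(\ve^{2n+1})$. Hence each centre has at most $C_2/\ve$ other centres within distance $2C_1\ve$. We can therefore colour the centres with at most $1+C_2/\ve$ colours, so that centres of the same colour are more than $2C_1\ve$ apart.

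We give each colour its own interval of length $3C_1\ve$ on the $s$-axis, and translate the copies of this colour to the middle of it. The total length is at most $l:=3C_1(1+C_2)$, which does not depend on $\ve$. The supports of the parametrizations are now disjoint. Together they define a plug over $D\times[0,l]$, whose parametrization is uniformly Lipschitz and moves points by $O(\ve)$.

\medskip
{\it The result is a $\sigma$-plug.} A leaf meets the copies in the order of their colours, and each of them at most once. Consider a leaf entering at $\delta_\ve w$, and measure its transverse position after applying $\delta_\ve^{-1}$. As long as this position is in $B(w,r)$, the leaf can only meet $M$ copies. Each of them displaces it by less than $r/(M+1)$. So the position stays in $B(w,r)$ until the leaf exits or is trapped. The true displacement is therefore $O(\ve)$, which is less than $\sigma$ for small $\ve$.

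Suppose that $\delta_\ve w$ is at distance $>\sigma$ from $\pa D$. Choose $g\in{\cal G}$ with $d(w,g)\leq r$; for small $\ve$, this $g$ has been kept. Unless the leaf is trapped earlier, it reaches the copy attached to $g$ inside $B(g,2r)$, and is trapped there.

It remains to make the foliation Morse--Smale. A leaf joining singular points of two different copies crosses a gap between colours, inside a compact part of the interior of $D$. By (\ref{equ:graph}), graphs supported in this gap realize all small contact isotopies, and these move any point in any direction. By Sard's theorem, arbitrarily $C^\infty$-small graphs in the gaps make all the connections transverse. The strict inequalities above are preserved.

Every leaf begins and ends at a singular point or on the boundary of the box. Ordering the singular points by colour, and then by the Lyapunov function of $P_0$, we see that no connection goes backwards. By Lemma 2.3 of \cite{EP-22}, there is then a Morse Lyapunov function. This ends the proof of Theorem \ref{theo:holder}. \hfill$\square$

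\section{Open problems}\label{sec:pb}

Theorem \ref{theo:escape} describes non-convexity in terms of bounded leaves. We have not described its robust form in terms of hyperbolic orbits, and the first question below suggests how to do so.
\begin{itemize}
\item Is every robustly non-convex hypersurface a $C^2$-limit of hypersurfaces having a leaf which goes from a contracting hyperbolic orbit to an expanding one? This seems to require a connecting lemma for characteristic foliations.
\item Can the hypersurface $Z'$ be chosen to satisfy Axiom A and the no-cycle condition? By Theorem \ref{theo:smale}, it cannot be Smale.
\item Are convex hypersurfaces dense in the Sobolev topologies $W^{1,q}$, $q<\infty$?
\item Let $Y$ be a cosphere bundle and let $Z'$ be an energy level of the symbol of a self-adjoint operator of degree $0$. There is no escape function at this energy, although $a$ has a sign on each recurrent piece. Does a limiting absorption principle hold?
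\end{itemize}

\section*{Appendices}
\appendix

\section{Chain recurrence}\label{app:chain}

Let $W$ be a smooth vector field on a closed manifold. A point $m$ is {\it chain recurrent} if, for all $\eta,T>0$, one can go from $m$ to $m$ along finitely many arcs of orbits of duration at least $T$, separated by jumps smaller than $\eta$.

A {\it heteroclinic cycle} consists of at least two distinct compact transitive invariant sets, arranged cyclically, together with orbits going from each of them to the next. These sets can be zeros, closed orbits or transitive hyperbolic sets. A cycle is {\it heterodimensional} if it contains hyperbolic sets with different indices, that is, with unstable manifolds of different dimensions.

We use the following standard properties of the chain recurrent set ${\cal R}$, see \cite{Co-78}.
\begin{enumerate}
\item ${\cal R}$ is compact and invariant. It is unchanged when $W$ is multiplied by a positive function.
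\item ${\cal R}$ does not meet the boundary of a compact domain into which $W$ points transversally.
\item A neighbourhood of ${\cal R}$ contains the chain recurrent set of every field close enough to $W$.
\item Every heteroclinic cycle is a connected subset of ${\cal R}$.
\end{enumerate}

\section{Prescribing an orbit of a Liouville field}\label{app:leaf}

Let $\Omega$ be a manifold with an exact symplectic form $d\lambda$. For a function $f$, define $W_f$ by $\iota(W_f)d\lambda=-(\lambda+df)$.

\begin{lemm}\label{lemm:leaf}
Let $C\subset\Omega$ be compact and let $f_*$ be smooth near $C$. Let $c:[0,\infty)\ra\Omega$ be a proper embedding which meets $C$ only at $c(0)$. Assume that $c$ is an integral curve of $W_{f_*}$ for small times and of $W_0$ for large times. Then there is $f\in C_c^\infty(\Omega)$ such that $df=df_*$ near $C$ and $c$ is an integral curve of $W_f$.
\end{lemm}

\begin{demo}
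We need $df=\omega$ at the points of $c$, where $\omega:=-\iota(\dot c)d\lambda-\lambda$. This covector equals $df_*$ for small times and vanishes for large times. Let $g$ be the primitive of $\omega(\dot c)$ which vanishes for large times. After adding a constant to $f_*$, we have $g=f_*\circ c$ for small times.

In a tubular neighbourhood of $c((0,\infty))$, let $f_1$ be the function which is affine on the fibres and has the $1$-jet $(g,\omega)$ along $c$. It vanishes identically over large times. Choose a neighbourhood of $C$ so small that $f_*$ and $f_1$ have the same $1$-jet at the points of $c((0,\infty))$ which it contains.

We glue three functions by a partition of unity: $f_*$ on this neighbourhood, $f_1$ on the tubular neighbourhood minus $C$, and $0$ on the complement of $C\cup c$. With a tubular neighbourhood whose fibres are small, the result $f$ has compact support. It equals $f_*$ near $C$ and has the required $1$-jet along $c$.
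\end{demo}

\end{document}
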